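# Control of Hyperbolic PDEs with Superlinear Coupling in a Time Independent of the Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Counter-convecting transport PDEs with linear coupling can be controlled from one boundary in a time that does not depend on the size of the coupling. For superlinear coupling, of which the defocusing cubic wave equation is the standard example, the known control times grow with the data. We show that they need not. Systems $y_{tt}-y_{xx}+f(y)=0$ on $(0,1)$, actuated at one end, are exactly controllable between arbitrary finite-energy states in every time $T>2$, and this threshold is optimal. The class includes all defocusing powers. With both ends actuated, $T>2$ suffices for every superquadratic potential, however fast it grows. In two and three space dimensions, the cubic wave equation is globally controllable from the exterior of a ball of radius $R$ in every time $T>6R$. The designs send a thin, rapidly oscillating pulse along a characteristic and use the coupling that it induces as an actuator.

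## I. Introduction

*a) Background:* Hu, Di Meglio, Vazquez and Krstic [1] showed that a linear system of $n+m$ transport PDEs, actuated at one boundary, can be brought to rest in a time determined by the transport speeds alone. Strong coupling affects the gains but not the time.

When the coupling is superlinear, a large state creates a strong coupling. The corresponding question is whether all states can still be controlled in one and the same time. The standard test case is
$$y_{tt}-y_{xx}+y^3=0,$$
which is a heterodirectional pair in Riemann coordinates. Its solutions are global in $t$. However, the usual step of exchanging $t$ and $x$ [1], [2], [3] turns it into a focusing equation, whose large solutions can blow up before reaching the actuated boundary.

*b) Literature:* For linear systems the time in [1] was reduced in [4], [5]; see [6] for a recent survey. Quasilinear systems are treated for small data in [2], [7].

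For the semilinear wave equation with large data, Zuazua [3] proved controllability in the time of the linear equation when $f$ grows more slowly than $|y|\ln^2|y|$. He also showed that blow-up prevents this for faster growth of the focusing sign. The growth condition was refined in [8].

For defocusing powers, one first dissipates the energy and then applies a local result [9], [10], or one follows a path of steady states [11]. In both cases the time depends on the data. Dehman and Lebeau [12] obtained a uniform time when the low frequencies of the data are small. Whether a uniform time exists for all data is a long-standing question, see [9], [13]. To our knowledge it has remained open even for the cubic equation in one dimension.

*c) Contribution:* We answer this question affirmatively in three settings.

- With one actuated end, any two states can be joined in any time $T>2$, and this fails for $T<2$ (Theorem III.3).
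- With two actuated ends, any $T>2$ suffices for every superquadratic potential (Theorem IV.2).
- For the cubic equation in $\mathbb R^2$ or $\mathbb R^3$, controlled outside a ball of radius $R$, any $T>6R$ suffices (Theorem V.2).

The mechanism is the same in all three. A fast oscillation of large amplitude, confined to a thin layer around a characteristic, propagates almost freely. On average it acts on the rest of the solution as a strong potential moving at the characteristic speed. Such a layer can collect a wave of any size and carry it out of the domain.

Using a large auxiliary trajectory is the idea of Coron's return method [14]. Generating new terms by fast oscillations is classical in geometric control and was brought to PDEs in [15]. In physics, the averaged effect of a pulse is known as the ponderomotive force. What is new here is the use of these ideas inside a characteristic layer.

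*d) Organization:* Section II presents the model. Section III treats actuation at one end, Section IV couplings of arbitrary growth, and Section V several space dimensions. Two technical results stated in Section III are proved in Section VI. Section VII lists open problems.

## II. System description

We consider, for $y(t,x)\in\mathbb R^n$ and $x\in(0,1)$,
$$y_{tt}-y_{xx}+f(y)=0,\tag{1}$$
$$y(t,0)=0,\qquad y(t,1)=U(t).\tag{2}$$
With $u=y_t-y_x$ and $v=y_t+y_x$, this is the $(n+n)$-state heterodirectional system
$$u_t+u_x=-f(y),\qquad v_t-v_x=-f(y),\qquad y=\tfrac12\int_0^x(v-u)\,d\xi,$$
with $u(t,0)=-v(t,0)$. The state $(y,y_t)$ belongs to
$$\mathcal E=\{(y_0,y_1)\in H^1(0,1)\times L^2(0,1):\ y_0(0)=0\}.$$

A *trajectory* is a distributional solution of (1) in $C([0,T];H^1)\cap C^1([0,T];L^2)$. It is determined by its initial state and its boundary values, so a control problem is solved by exhibiting a trajectory with the prescribed end states. By d'Alembert's formula, trajectories have the form
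$$y=P(t+x)+Q(t-x)+I(t,x),\qquad P,Q\in H^1,\quad I\in C^1.\tag{3}$$
Hence $U\in H^1(0,T)$, and $u(\cdot,1)$, $v(\cdot,1)$ belong to $L^2(0,T)$. Our results therefore also hold for Neumann actuation and for the actuation $v(t,1)=R_1u(t,1)+U(t)$ used in [1].

**Assumption 1.** The map $f=\nabla F$ is locally Lipschitz, $f(0)=0$, and $F(y)\ge-c_0(1+|y|^2)$ for some $c_0$.

By conservation of energy, every state then generates a trajectory with constant boundary values, defined for all $t\in\mathbb R$. We call it the *free trajectory* through that state.

**Assumption 2.** There are $A_j\in\mathbb R^n$, positive numbers $\delta_j\to0$, an invertible symmetric matrix $C$ and a vector $c$ such that, locally uniformly in $z$,
$$\frac{\delta_j}{2}\big[f(z+A_j)+f(z-A_j)\big]\to Cz+c,\qquad \delta_j^2\big[f(z+2A_j)+f(z-2A_j)\big]\to0.$$

*Remark 1:* Both assumptions hold in the following cases.

- $f(y)=|y|^{p-1}y$ on $\mathbb R^n$, with any $p>1$. Take $A_j=je$ with $|e|=1$ and $\delta_j=j^{1-p}$. Then $C=I+(p-1)ee^T$.
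- $n=1$ and $f$ is a polynomial of odd degree $p\ge3$, with positive leading coefficient and $f(0)=0$. Take $A_j=j$ and $\delta_j=j^{1-p}$.
- $n=1$, $f$ is odd and $C^1$, and as $A\to+\infty$ one has $f'(A)\to+\infty$, $f'(A+z)/f'(A)\to1$ locally uniformly in $z$, and $f'(2A)=o(f'(A)^2)$. Take $A_j=j$ and $\delta_j=1/f'(j)$. This covers $y\ln^p(e+y^2)$ for all $p>0$, and $y\exp((1+y^2)^{\gamma/2})$ for $0<\gamma<1$.

*Remark 2:* Two $H^1$ solutions on opposite sides of a characteristic, with the same trace on it, form a solution together. Indeed, in null coordinates $(a,b)$ in which the characteristic is $a=0$, the equation reads $4\partial_b(y_a)+f(y)=0$. Only a tangential derivative falls on the $L^2$ function $y_a$, so no measure appears on $a=0$. If the pieces have the form (3), the result is a trajectory.

## III. Control from one boundary in minimum time

Fix $T>2$ and two states in $\mathcal E$. Let $Y^0$ be the free trajectory through the first state at $t=0$. Let $Y^1$ be the free trajectory through the second state at $t=T$.

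### A. Reduction to an integral equation

Set $a=t+x-1$ and $b=t-x-1$, so that (1) becomes $4y_{ab}+f(y)=0$. Let $0<\delta\le T-2$. We take $y=Y^0$ on $\{a\le0\}$, which contains the initial line, and $y=Y^1$ on $\{b\ge\delta\}$, which contains the final line.

It remains to solve (1) on $\{a\ge0,\ b\le\delta\}$, with $y=0$ at $x=0$, and with the characteristic data
$$\alpha(r)=Y^0\big(1-\tfrac r2,\tfrac r2\big),\qquad \beta_\delta(r)=Y^1\big(1+\delta+\tfrac r2,\tfrac r2\big),\qquad 0\le r\le2.$$
These functions are in $H^1$ and vanish at $r=0$. We extend them by zero to $r<0$. As $\delta\to0$, $\beta_\delta\to\beta_0$ uniformly.

We stretch the layers $0<a<\delta$ and $0<b<\delta$ by setting
$$a=\ell(\xi),\qquad \delta-b=\ell(\eta),\qquad \ell(s)=\begin{cases}\delta s,& s\le1,\\ \delta+s-1,& s\ge1.\end{cases}$$
The boundary $x=0$ becomes $\xi+\eta=1$, and the region to be filled is contained in
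$$\mathcal P=\{(\xi,\eta)\in[0,3]^2:\ \xi+\eta\ge1\}.$$
This polygon consists of the *corner* $\{\xi,\eta\le1\}$, the two *strips* $[0,1]\times[1,3]$ and $[1,3]\times[0,1]$, and the *square* $[1,3]^2$.

For a bounded function $h$ on $\mathcal P$, put
$$\mathcal I[h](\xi,\eta)=\frac14\iint_{\mathcal P\cap([0,\xi]\times[0,\eta])}h.$$
For $\varphi\in H^1_0(0,1;\mathbb R^n)$, extended by zero, put
$$z_0[\varphi,\delta](\xi,\eta)=\varphi(\xi)-\varphi(1-\eta)+\alpha(\eta-1)+\beta_\delta(\xi-1).$$
Consider the equation
$$y=z_0[\varphi,\delta]+\mathcal I\big[\ell'(\xi)\ell'(\eta)f(y)\big].\tag{4}$$

A continuous solution of (4) satisfies (1) and has the form (3). It vanishes on $\xi+\eta=1$ and takes the required values on $\xi=0$ and on $\eta=0$. By Remark 2, **the two states are joined in time $T$ as soon as (4) has a continuous solution on $\mathcal P$ for some $\varphi$ and some $\delta\le T-2$.**

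To pass to limits in (4) we use the next lemma, in which $\mathcal P$ may be any compact polygon in $[0,\infty)^2$. Call $g(\xi,\eta,z)$ *admissible* if it is measurable and, for $z$ in each bounded set, bounded and Lipschitz in $z$ uniformly in $(\xi,\eta)$.

**Lemma III.1.** *Let $g$ and $g_k$ be admissible, and let $z$ be a continuous solution of $z=z_0+\mathcal I[g(\cdot,z)]$. Let $z_{0,k}$ be continuous and converge uniformly to $z_0$. Assume one of the following:*

*(i) $g_k\to g$ uniformly on $\mathcal P\times B$ for every bounded set $B$;*

*(ii) the $g_k$ are admissible with constants independent of $k$, and $g_k(\cdot,z(\cdot))\to g(\cdot,z(\cdot))$ weakly-$*$ in $L^\infty(\mathcal P)$.*

*Then, for large $k$, the equation $z_k=z_{0,k}+\mathcal I[g_k(\cdot,z_k)]$ has a continuous solution, and $z_k\to z$ uniformly.*

The proof is in Section VI-A. Since $f(0)=0$, the case $z=0$ gives the following fact.

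**(S)** The equation $z=z_0+\mathcal I[f(z)]$ has a continuous solution whenever $z_0$ is continuous and $\sup|z_0|$ is small enough.

### B. Target system

We will choose $\varphi$ so that (4) behaves like the target system
$$z=z_0[\psi,0]+\mathcal I[g_*(\cdot,z)],\qquad g_*=\begin{cases}0&\text{in the corner},\\ Cz+c&\text{in the strips},\\ f(z)&\text{in the square}.\end{cases}\tag{5}$$
This system is linear in the strips, so blow-up can only occur in the square. The profile $\psi$ is used to make the data entering the square small.

**Theorem III.2.** *There is $\psi\in H_0^1(0,1;\mathbb R^n)$ for which (5) has a continuous solution on $\mathcal P$.*

The proof is in Sections VI-B and VI-C.

### C. Control law and main result

Define on $[0,1]$, and extend by zero,
$$\theta_k(s)=\max\{-1,\min\{1,\,k\sin(2\pi ks)\}\}.$$
This function belongs to $H_0^1(0,1)$. It coincides with the square wave $s_k(s)=\operatorname{sign}\sin(2\pi ks)$ outside a set of measure $O(1/k)$. The control is the trace at $x=1$ of the glued solution, with (4) solved for
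$$\delta=\delta_j,\qquad \varphi=\psi+A_j\theta_k.\tag{6}$$
Here $\psi$ is chosen first, then $j$, then $k$.

**Theorem III.3.** *Let Assumptions 1 and 2 hold and let $T>2$. For any two states in $\mathcal E$, there is $U\in H^1(0,T)$ such that the solution of (1)–(2) goes from the first at $t=0$ to the second at $t=T$. This is false for every $T<2$.*

*Proof:* Take $\psi$ from Theorem III.2. Define $g^j=f(z)$ in the square, and
$$g^j=\frac{\delta_j}{2}\big[f(z+A_j)+f(z-A_j)\big]\quad\text{in the strips},$$
$$g^j=\frac{\delta_j^2}{4}\big[f(z+2A_j)+2f(z)+f(z-2A_j)\big]\quad\text{in the corner}.$$
By Assumption 2, $g^j\to g_*$ uniformly for bounded $z$. Also $z_0[\psi,\delta_j]\to z_0[\psi,0]$ uniformly. By Lemma III.1(i), we can fix $j$, with $\delta_j\le T-2$, such that
$$z^j=z_0[\psi,\delta_j]+\mathcal I[g^j(\cdot,z^j)]$$
has a continuous solution.

Now insert (6) in (4), and write $y=z+A_j\theta_k(\xi)-A_j\theta_k(1-\eta)$. The equation becomes $z=z_0[\psi,\delta_j]+\mathcal I[g_k(\cdot,z)]$, where
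$$g_k(\xi,\eta,z)=\ell'(\xi)\ell'(\eta)\,f\big(z+A_j\theta_k(\xi)-A_j\theta_k(1-\eta)\big).$$
Since $j$ is fixed, the $g_k$ are admissible uniformly in $k$.

Replacing $\theta_k$ by $s_k$ changes $g_k$ only on a set whose measure tends to zero. After this replacement, $g_k(\cdot,z^j)-g^j(\cdot,z^j)$ is a linear combination of
$$s_k(\xi),\qquad s_k(1-\eta),\qquad s_k(\xi)s_k(1-\eta),$$
with bounded coefficients independent of $k$. These three functions tend to zero weakly-$*$. By Lemma III.1(ii), equation (4) has a continuous solution for large $k$. This proves the first claim.

Let $T<2$ and $0<x_0<1-T/2$. By finite speed of propagation, $y(T/2,x_0)$ is determined by the initial state, and also by the final state. Take two free trajectories that differ at $(T/2,x_0)$. No control joins the initial state of the first to the final state of the second. ∎

*Remark 3:* As in the motion planning design of [1], the control is parametrized by the output at the unactuated end. Here that output is $y_x(t,0)=2\delta^{-1}\varphi'((t-1)/\delta)$ for $1<t<1+\delta$. For $f(y)=y^3$, the pulse has width $\delta$ and amplitude $\delta^{-1/2}$, and $C=3$, $c=0$.

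## IV. Couplings of arbitrary growth

Assumption 2 excludes exponential couplings such as $\sinh y$. In this section both ends are actuated, states belong to $H^1(0,1)\times L^2(0,1)$, and Assumption 2 is replaced by
$$F(y)/|y|^2\to+\infty\qquad\text{as }|y|\to\infty.\tag{7}$$

### A. Pulse design

**Lemma IV.1.** *Under Assumption 1 and (7), for every $N>0$ there are finitely many $A_i\in\mathbb R^n$ and weights $p_i>0$, with $\sum p_i=1$, such that*
$$G(z):=\sum_ip_i\big[F(z+A_i)-F(A_i)\big]\ge N|z|^2\qquad\text{for all }z.$$

*Proof:* The function $F_N=F-N|\cdot|^2$ grows superlinearly. For $\lambda\in\mathbb R^n$, let $A_\lambda$ minimize $F_N(A)-\lambda\cdot A$. Then $f(A_\lambda)=\lambda+2NA_\lambda$ and
$$F(z+A_\lambda)-F(A_\lambda)\ge N|z|^2+f(A_\lambda)\cdot z.\tag{8}$$
Comparison with $A=0$ gives $\lambda\cdot A_\lambda\ge\min F_N-F_N(0)$. Hence $\lambda\cdot f(A_\lambda)>0$ for all large $|\lambda|$.

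The vectors $f(A_\lambda)$ therefore lie in no closed half-space bounded by a hyperplane through the origin. So some finite convex combination of them vanishes. The same combination of the inequalities (8) gives the result. ∎

### B. Main result

**Theorem IV.2.** *Let Assumption 1 and (7) hold and let $T>2$. Any two states in $H^1(0,1)\times L^2(0,1)$ are joined in time $T$ by a trajectory of (1), whose traces at $x=0$ and $x=1$ are the controls.*

*Proof:* In this proof $a=t-x$ and $b=t+x$. Fix $0<\delta<\min\{1,(T-2)/2\}$. On $\{a\le0\}$ we take the free trajectory through the initial state. Extend its trace on $a=0$ to a function $\alpha\in H^1(-1,3)$ with $\alpha(-1)=0$, and put $E=\|\alpha'\|_{L^2}^2$.

With $G$ from Lemma IV.1, consider on $[0,\delta]\times[-1,3]$ the equation
$$z(a,b)=\alpha(b)-\frac14\int_0^a\!\!\int_{-1}^b\nabla G(z).$$
We have $z(a,-1)=0$ and $\partial_a|z_b|^2=-\frac12\partial_bG(z)$. Therefore
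$$\int_{-1}^b|z_b(a,b')|^2db'+\frac12\int_0^aG(z(a',b))\,da'\le E.$$
In particular $|z|\le2\sqrt E$, so the local solution extends to the whole rectangle.

Integrating in $b$, we find $a_*\in(0,\delta]$ with $\|z(a_*,\cdot)\|_{L^2}^2\le8E/(N\delta)$. It follows that
$$\sup_b|z(a_*,b)|^2\le2\|z(a_*,\cdot)\|_{L^2}\|z_b(a_*,\cdot)\|_{L^2}\le 2E\sqrt{8/(N\delta)}.$$
Given $\varepsilon>0$, we fix $N$ so that $\sup_b|z(a_*,b)|<\varepsilon$.

Consider the $1/k$-periodic step function that equals $A_i$ on a fraction $p_i$ of each period. Let $\varphi_k\in H^1_0(0,a_*)$ be uniformly bounded and agree with it outside a set whose measure tends to zero. Then $f(z+\varphi_k(a))\to\nabla G(z)$ weakly-$*$. By Lemma III.1(ii), for large $k$ there is a solution $y=z_k+\varphi_k(a)$ of (1) on $0\le a\le a_*$, with $y=\alpha$ on $a=0$ and $|y|<\varepsilon$ on $a=a_*$.

The same construction with time reversed gives a solution on $\{b\ge b_*\}$, for some $b_*\in[T-\delta,T)$. It takes the final state at $t=T$ and satisfies $|y|<\varepsilon$ on $b=b_*$.

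The remaining region lies in the square $a,b\in[a_*,b_*]$. Since $b_*-a_*>2$, the vertex $(a_*,b_*)$ lies in $x>1$. We extend the two traces beyond $x=1$ to $H^1$ functions that are bounded by $\varepsilon$ and vanish at this vertex. In the variables $(a-a_*,\,b_*-b)$, the resulting characteristic problem is the equation in (S), on a square of side at most $T$. It is solvable if $\varepsilon$ was chosen small enough in terms of $f$ and $T$. Remark 2 completes the proof. ∎

## V. The cubic wave equation in several dimensions

### A. Definition of the problem

Let $d\in\{2,3\}$, and let $B_R$ be the ball of radius $R$ centered at the origin. Consider
$$y_{tt}-\Delta y+y^3=h\quad\text{in }\mathbb R^d,\qquad h=0\ \text{in }B_R.\tag{9}$$
We use three classical facts.

1. For $h\in L^2_{\rm loc}(\mathbb R;L^2)$, equation (9) is globally well posed in $H^1\times L^2$ [16]. By the energy flux estimate, its solutions have locally $H^1$ traces on characteristic hyperplanes.
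2. Let $Q$ be open and $\kappa\in C_c^\infty(Q)$. If $y\in H^1(Q)$ and $\Box y:=y_{tt}-\Delta y\in L^2(Q)$, then $\kappa y\in C(\mathbb R;H^1)\cap C^1(\mathbb R;L^2)$. Its norm there is at most $C_\kappa(\|y\|_{H^1(Q)}+\|\Box y\|_{L^2(Q)})$. This is the energy estimate for $\kappa y$.
3. The linear wave equation in $B_\rho$ with Dirichlet condition is exactly controllable in $H_0^1\times L^2$ in any time greater than $2\rho$, by $L^2$ controls supported in any given neighborhood of the boundary [17, Ch. VII].

### B. Pulse design

**Proposition V.1.** *Let $\tau>2\rho$, and fix a state in $H^1(\mathbb R^d)\times L^2(\mathbb R^d)$. There are solutions of $\Box y+y^3=0$ in*
$$C([0,\tau];H^1(B_\rho))\cap C^1([0,\tau];L^2(B_\rho))$$
*that start from the restriction of this state and whose state at time $\tau$ is arbitrarily small.*

*Proof:* Fix $\rho'$ with $\rho<\rho'<\tau/2$, and let $Q=(-1,\tau+1)\times B_{\rho'}$. Write $x=(x_1,x')$ and
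$$a=t-x_1-\rho',\qquad b=t+x_1,\qquad \Box=4\partial_a\partial_b-\Delta_{x'}.$$
On $\{a<0\}$, which contains $\{0\}\times B_{\rho'}$, we take the uncontrolled solution $Y$.

On $\{a>0\}$ we look for $y=\varphi(a)+e^b\zeta$, with $\varphi$ Lipschitz and supported in $[0,\delta]$. Let $\chi\in C_c^\infty(\mathbb R^d)$ equal $1$ on the projection of $Q$ to the variables $(b,x')$. It suffices to solve, for $0\le a\le\tau+1$,
$$4(1+\partial_b)\zeta_a-\Delta_{x'}\zeta+3\varphi^2\zeta+\chi\big(e^{2b}\zeta^3+3\varphi e^b\zeta^2+\varphi^3e^{-b}\big)=0,\tag{10}$$
with $\zeta|_{a=0}=\zeta_0:=\chi e^{-b}Y|_{a=0}$. We regard $a$ as time. Function spaces refer to $(b,x')\in\mathbb R^d$, and $\zeta_0\in H^1$ by fact 1.

Let $(\omega,\xi)$ be the Fourier variables and $m=4(1+i\omega)$, so that $\operatorname{Re}(1/m)=4/|m|^2$. For a constant $V\ge0$, let $S_V(a)$ and $K_V(a)$ be the Fourier multipliers with symbols
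$$e^{-a(|\xi|^2+V)/m}\qquad\text{and}\qquad m^{-1}e^{-a(|\xi|^2+V)/m}.$$
Since $se^{-4as^2}\le a^{-1/2}$ for $s\ge0$, we have, uniformly in $V$,
$$\|S_V(a)\|_{H^1\to H^1}\le1,\qquad \|K_V(a)\|_{L^2\to H^1}\le1+a^{-1/2}.\tag{11}$$
Both families are strongly continuous for $a>0$. Since $H^1\subset L^6$, the map $\mathcal N(\zeta)=\chi e^{2b}\zeta^3$ is Lipschitz from bounded sets of $H^1$ to $L^2$. Fix a small $\varepsilon>0$.

*Step 1: the averaged pulse.* Take $V=W/\delta$ and consider, on $[0,\delta]$,
$$\bar\zeta(a)=S_V(a)\zeta_0-\int_0^aK_V(a-a')\mathcal N(\bar\zeta(a'))\,da'.$$
By (11), for small $\delta$ this is a contraction on the ball of radius $\|\zeta_0\|_{H^1}+1$ in $C([0,\delta];H^1)$. The integral term is $O(\sqrt\delta)$, uniformly in $W$.

The symbol of $S_V(\delta)$ has modulus at most $e^{-4W/|m|^2}$. By dominated convergence, $S_V(\delta)\zeta_0\to0$ in $H^1$ as $W\to\infty$, uniformly in $\delta$. We fix $W$, and then $\delta<(\tau-2\rho')/2$, so that $\|\bar\zeta(\delta)\|_{H^1}<\varepsilon$.

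*Step 2: the oscillating pulse.* Take $\varphi=\varphi_k=\sqrt{2V/3}\,\sin(2\pi ka/\delta)$ on $[0,\delta]$. Equation (10) becomes
$$\zeta(a)=S_V(a)\zeta_0-\int_0^aK_V(a-a')\big[\mathcal N(\zeta)+P_k(a',\zeta)\big]da',\tag{12}$$
where
$$P_k(a,\zeta)=(3\varphi_k^2-V)\zeta+3\varphi_k\chi e^b\zeta^2+\varphi_k^3\chi e^{-b}.$$
The coefficients $3\varphi_k^2-V$, $\varphi_k$ and $\varphi_k^3$ are bounded and tend to zero weakly-$*$. We claim that
$$r_k(a):=\int_0^aK_V(a-a')P_k(a',\bar\zeta(a'))\,da'\to0\quad\text{in }C([0,\delta];H^1).$$

Each term of $r_k(a)$ is one of these coefficients integrated against
$$\Gamma_a(a')=1_{a'<a}K_V(a-a')g(a'),\qquad g\in C([0,\delta];L^2).$$
Against a fixed element of $L^1(0,\delta;H^1)$ such integrals tend to zero in norm, by approximation with step functions. By (11) and strong continuity, $a\mapsto\Gamma_a$ is continuous into $L^1(0,\delta;H^1)$. Its range is therefore compact, and the convergence is uniform in $a$. This proves the claim.

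Inside the brackets of (12), replace $\zeta$ by its projection on the ball of $H^1$ of radius $\sup_a\|\bar\zeta\|_{H^1}+1$. The brackets are then globally Lipschitz, uniformly in $k$. By (11), the right side is a $\frac12$-contraction for the norm $\sup_ae^{-\lambda a}\|\zeta(a)\|_{H^1}$, for some $\lambda$ independent of $k$. Its fixed point satisfies
$$\sup_a\|\zeta-\bar\zeta\|_{H^1}\le2e^{\lambda\delta}\sup_a\|r_k\|_{H^1}.$$
For large $k$ the projection is therefore inactive and $\|\zeta(\delta)\|_{H^1}<\varepsilon$. We fix such a $k$.

*Step 3: behind the pulse.* For $a\ge\delta$ we have $\varphi=0$. By (11) with $V=0$, and since $\mathcal N$ is cubic, the contraction principle extends $\zeta$ up to $a=\tau+1$ with $\|\zeta(a)\|_{H^1}\le2\varepsilon$, provided $\varepsilon$ is small.

*Step 4: regularity and smallness.* Write (10) as $m\hat\zeta_a+|\xi|^2\hat\zeta=-\hat H$, where $H$ is bounded in $a$ with values in $L^2$. Multiplying by the conjugate of $\hat\zeta_a$ and taking real parts gives
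$$4|\hat\zeta_a|^2+\tfrac12|\xi|^2\partial_a|\hat\zeta|^2\le|\hat H|\,|\hat\zeta_a|.$$
Hence, for $0\le a_0<\tau+1$,
$$\int_{a_0}^{\tau+1}\|\zeta_a\|_{L^2}^2\,da\le\|\zeta(a_0)\|_{H^1}^2+\int_{a_0}^{\tau+1}\|H\|_{L^2}^2\,da.\tag{13}$$

With $a_0=0$, this shows that the glued function $y$ belongs to $H^1(Q)$. Moreover $y^3\in L^2(Q)$. The argument of Remark 2 shows that $y$ solves the equation across $a=0$, because $\Delta_{x'}$ is also tangential. Fact 2 gives the stated regularity in time.

Finally, let $s=\min\{1,(\tau-2\rho')/2\}$. The cylinder $Q'=(\tau-s,\tau+s)\times B_{\rho'}$ lies in $\{a>\delta\}$. By Step 3 and (13) with $a_0=\delta$,
$$\|y\|_{H^1(Q')}+\|y^3\|_{L^2(Q')}=O(\varepsilon),$$
with a constant independent of $W$, $\delta$ and $k$. By fact 2, the state at time $\tau$ is $O(\varepsilon)$ in $B_\rho$. ∎

### C. Main result

**Theorem V.2.** *Let $d\in\{2,3\}$ and $T>6R$. For any two states in $H^1(\mathbb R^d)\times L^2(\mathbb R^d)$, there is $h\in L^2((0,T)\times\mathbb R^d)$, vanishing in $B_R$, such that the solution of (9) goes from the first to the second in time $T$. If the second state is zero, $T>4R$ suffices.*

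*Proof:* Let $\tau=T/3$ and choose $R<R'<\rho<\tau/2$. On $[0,\tau]$, apply Proposition V.1 to the initial state. On $[2\tau,T]$, apply it with time reversed to the final state.

Multiply the resulting small states at times $\tau$ and $2\tau$ by a function in $C_c^\infty(B_\rho)$ equal to $1$ on $B_{R'}$. By fact 3, for every source $g\in L^2$ these two states are joined by a Dirichlet solution of $\Box y=g+h'$ in $B_\rho$, with $h'$ vanishing in $B_{R'}$. This solution can be chosen as a bounded linear function of $g$ and the two states. Since the states are small, substituting $g=-y^3$ defines a contraction on a small ball of $C([\tau,2\tau];H_0^1)$.

Concatenation gives a solution $y$ of $\Box y+y^3=0$ on $(0,T)\times B_{R'}$ with the prescribed end states.

Let $w^0$ and $w^1$ be the linear waves in $\mathbb R^d$ with the prescribed states at $t=0$ and $t=T$, respectively. Put $w=\vartheta(t)w^0+(1-\vartheta(t))w^1$, where $\vartheta$ is smooth, equal to $1$ near $0$ and to $0$ near $T$. Take $\kappa\in C_c^\infty(B_{R'})$ equal to $1$ on $B_R$. Then
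$$\tilde y=\kappa y+(1-\kappa)w$$
has the prescribed end states, and $h=\Box\tilde y+\tilde y^3$ is in $L^2$ and vanishes in $B_R$.

For a zero target, take $\tau=T/2$ and omit the third interval. ∎

*Remark 4:* Let $\Omega\subset B_R$ be a Lipschitz domain. Extending the two states to $\mathbb R^d$ and restricting the solution to $\Omega$ gives global controllability from the whole boundary of $\Omega$, in the same times.

## VI. Proofs of Lemma III.1 and Theorem III.2

### A. Successive approximations

We prove Lemma III.1. Let $\mathcal P\subset[0,L]^2$. By induction,
$$\mathcal I^q[1]\le\frac{(\xi\eta/4)^q}{(q!)^2}\le\frac{(L^2/4)^q}{q!}.\tag{14}$$
Let $\pi$ be the projection of $\mathbb R^n$ on the closed ball of radius $\sup|z|+1$. The function $g_k(\cdot,\pi\,\cdot)$ is globally Lipschitz. By (14), successive approximations converge to a continuous solution of
$$z_k=z_{0,k}+\mathcal I[g_k(\cdot,\pi z_k)].$$

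In case (i), we write
$$g_k(\pi z_k)-g(z)=(g_k-g)(\pi z_k)+\big[g(\pi z_k)-g(z)\big].$$
In case (ii), we write
$$g_k(\pi z_k)-g(z)=(g_k-g)(z)+\big[g_k(\pi z_k)-g_k(z)\big].$$

In both cases $\mathcal I$ applied to the first term tends to zero uniformly. In case (ii), this is because these integrals converge pointwise and are uniformly Lipschitz. The bracket is bounded by $\Lambda|z_k-z|$, with $\Lambda$ independent of $k$. Hence
$$|z_k-z|\le\varepsilon_k+\Lambda\,\mathcal I[|z_k-z|],\qquad\varepsilon_k\to0.$$
Iterating and using (14) gives $|z_k-z|\le\varepsilon_ke^{\Lambda L^2/4}$. For large $k$ the projection is inactive, which proves the lemma. ∎

### B. Solution of the target system along characteristics

In the corner, (5) gives $z=\psi(\xi)-\psi(1-\eta)$. In the strips it reduces to two linear characteristic problems, for $s\in[0,1]$ and $r\in[0,2]$. The function $w^1(s,r)=z(s,1+r)$ solves
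$$4w^1_{sr}=Cw^1+c,\qquad w^1(0,r)=\alpha(r),\qquad w^1(s,0)=\psi(s).$$
The function $w^2(s,r)=z(1+r,s)$ solves
$$4w^2_{sr}=Cw^2+c,\qquad w^2(0,r)=\beta_0(r),\qquad w^2(s,0)=-\psi(1-s).$$
Both problems have continuous solutions, by successive approximations.

Let
$$J(s)=\sum_{q\ge0}\frac{(Cs/4)^q}{(q!)^2},\qquad\text{so that}\qquad J'+sJ''=\tfrac14CJ.$$
For $\phi\in H^1$ with $\phi(0)=0$, the function $\int_0^sJ((s-\sigma)r)\phi'(\sigma)\,d\sigma$ solves $4w_{sr}=Cw$. It vanishes at $s=0$ and equals $\phi$ at $r=0$. The traces entering the square are therefore
$$z(1,1+r)=\gamma_1(r)+\int_0^1J((1-\sigma)r)\psi'(\sigma)\,d\sigma,$$
$$z(1+r,1)=\gamma_2(r)+\int_0^1J(\sigma r)\psi'(\sigma)\,d\sigma.\tag{15}$$
Here $\gamma_1,\gamma_2$ do not depend on $\psi$, and they belong to
$$X=\{\gamma\in C([0,2];\mathbb R^n):\ \gamma(0)=0\}.$$

In the square, (5) reads
$$z(\xi,\eta)=z(\xi,1)+z(1,\eta)+\frac14\int_1^\xi\!\!\int_1^\eta f(z).$$
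By (S), this equation is solvable if both traces in (15) are uniformly small. Theorem III.2 thus follows from the next proposition, which says that one profile can cancel both traces at once, to any accuracy.

### C. Simultaneous approximation of the two traces

**Proposition VI.1.** *As $\psi$ ranges over $H_0^1(0,1;\mathbb R^n)$, the pairs of integrals in (15) form a dense subspace of $X\times X$.*

*Proof:* The integrals belong to $X$ because $\int_0^1\psi'=0$. Diagonalizing $C$, we may assume that $n=1$ and that $C$ is a nonzero real number. Then $|J(s)|\le e^{\sqrt{|Cs|}}$ for complex $s$. For real $s$ with $Cs\le0$, $J(s)$ equals the Bessel function $\mathrm J_0(\sqrt{|Cs|})$, so $|J(s)|\le1$.

Let $\mu_1,\mu_2$ be finite signed measures on $(0,2]$ that together annihilate the subspace. Define
$$h_i(\sigma)=\int J(\sigma r)\,d\mu_i(r),\qquad i=1,2.$$
These are entire functions of order at most $1/2$, and both are bounded on the half-line $C\sigma\le0$.

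The function $h_1(1-\sigma)+h_2(\sigma)$ is orthogonal to all functions of mean zero in $L^2(0,1)$. It is therefore constant on $[0,1]$, and hence on $\mathbb C$. It follows that $h_2$ is also bounded on the half-line $C(1-\sigma)\le0$. The two half-lines point in opposite directions, so $h_2$ is bounded on $\mathbb R$.

Since the order of $h_2$ is less than $1$, the Phragmén–Lindelöf principle bounds it in the upper and lower half-planes. By Liouville's theorem $h_2$ is constant, and then so is $h_1$.

Their Taylor coefficients give $\int r^q\,d\mu_i=0$ for all $q\ge1$. By the Weierstrass theorem, $\mu_1=\mu_2=0$. The Hahn–Banach theorem concludes the proof. ∎

## VII. Concluding remarks

For the superlinear systems considered here, as for linear ones, the control time need not depend on the strength of the coupling or on the size of the state. With one actuated end, its infimum is the time a wave needs to cross the domain and return.

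The controls are open loop, and the proofs give no useful bound on their size. It would be valuable to determine the cost of control in fixed time, and to realize the pulses by a feedback that tolerates measurement errors.

The times in Theorems IV.2 and V.2 are not claimed to be optimal. We have also not treated exponential couplings with a single actuated end, or systems with several distinct speeds as in [1]. In several dimensions, the natural next steps are other subcritical powers and general control regions satisfying the geometric control condition.
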